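\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\title{Anomalous heat conduction for anharmonic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A chain of oscillators which conserves momentum is expected to have an infinite thermal conductivity. A standard model for this question is a Hamiltonian chain in which neighboring particles also exchange their momenta at random times. We prove that the Green--Kubo conductivity of this model is infinite for a general anharmonic potential, including those of Fermi, Pasta, Ulam and Tsingou: the Laplace transform of the current correlation is at least of order $\lambda^{-1/4}$. For the deterministic chain, we prove that the conductivity and the viscosity cannot both be finite, and that their sum has growth exponent at least $2-\sqrt3$. The proofs are phrased in terms of a spectral formula for the asymptotic variance of a non-reversible dynamics.
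\end{abstract}

\noindent\textbf{MSC.} Primary: 82C70, 60K35; Secondary: 37K60, 47D07

\section{Introduction}

Fourier's law states that the heat current is proportional to the temperature gradient. Deciding which microscopic dynamics obey it is an old problem in statistical mechanics, see e.g. \cite{BLR,LLP}. The conductivity is usually defined by the Green--Kubo formula, that is, as the asymptotic variance of the time average of the energy current. For a one-dimensional chain which conserves momentum, such as the Fermi--Pasta--Ulam--Tsingou (FPUT) chain, simulations and physical arguments indicate that this variance is infinite. The Green--Kubo integral up to time $t$ should generically grow like $t^{1/3}$ \cite{NR,Spohn}.

For deterministic chains, divergence is known in integrable cases, where an additional conserved quantity is correlated with the current \cite{Mazur,Zotos}. The general argument of \cite{PC} uses the total momentum in this way, but this contribution has to be subtracted in the Green--Kubo formula \cite{BLR,NR}. To make the problem more tractable, Basile, Bernardin and Olla \cite{BBO1,BBO2} added to the dynamics a noise which conserves energy and momentum. They proved divergence for harmonic interactions, and obtained upper bounds for anharmonic ones; see also the survey \cite{BBJKO} and the simulations in \cite{ILOS}. To our knowledge, divergence in the anharmonic case has remained open. The closest result is due to Bernardin and Gon\c{c}alves \cite{BG}, who proved it for a related model with two conserved quantities and an exponential potential. In another direction, Prosen \cite{Prosen} and Doyon \cite{Doyon} bounded transport coefficients from below by means of quantities that are quadratic in the conserved fields. Superdiffusive bounds are derived in \cite{Doyon} from assumptions on the clustering of space-time correlations. We make no assumption of this kind.

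The model is the following. Each site $x$ of the ring $\Z/N\Z$ carries a stretch $r_x$ and a momentum $p_x$, which evolve by
\begin{equation} \label{eq:chain}
\dot r_x = p_{x+1}-p_x, \qquad \dot p_x = V'(r_x)-V'(r_{x-1}).
\end{equation}
In addition, $p_x$ and $p_{x+1}$ are exchanged at rate $\gamma\ge0$, independently for each $x$. The process starts from the invariant product measure with one-site density proportional to $\exp(-(p^2/2+V(r)+Pr)/T)$, where $T$ is the temperature and $P$ the pressure. After subtraction of its projection on the momentum, the normalized total energy current is
\[
J=-N^{-1/2}\sum_x (V'(r_x)+P)\,p_{x+1},
\]
and we study
\begin{equation} \label{eq:GK}
\kappa_N(\lambda)=\int_0^\infty e^{-\lambda t}\,\E[J(t)J(0)]\,\dd t .
\end{equation}
Up to a factor $T^{-2}$ and a finite contribution from the noise, the conductivity is the limit of $\kappa_N(\lambda)$ as $N\to\infty$ and then $\lambda\to0$. The viscosity $\zeta_N(\lambda)$ is defined likewise from the momentum current.

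Our main result is that, for every $\gamma>0$ and under mild conditions on $V$,
\begin{equation} \label{eq:main}
\liminf_{N\to\infty}\kappa_N(\lambda)\ge C^{-1}\lambda^{-1/4}, \qquad 0<\lambda<1.
\end{equation}
This is Theorem \ref{th:noise}. For $\gamma=0$, Theorem \ref{th:det} gives an alternative: either the conductivity is infinite, or the viscosity diverges at the largest possible rate $1/\lambda$. Thus the deterministic FPUT chain never has finite Navier--Stokes--Fourier coefficients. We do not rule out the second case for FPUT potentials, but we do so for the inverse square potential.

We phrase our bounds using a formula from the work of Hwang, Normand and Wu \cite{HNW} on Monte Carlo algorithms. They write the asymptotic variance of a dynamics with generator $-S+A$, where $S$ is positive and $A$ antisymmetric, as the integral of $2/(1+y^2)$ against a spectral measure of $B=iS^{-1/2}AS^{-1/2}$. It follows that $A$ reduces the variance, and that only the component in the kernel of $B$ survives when $A$ is large. We use this formula in the other direction: a vector which is almost in the kernel, and is correlated with the current, forces the variance to be large. Our vector is the energy flux carried by long sound waves. The difficulty is that its time derivative involves the nonlinear part of the force $V'(r_x)$, on which the noise has no effect. When $\gamma>0$, we remove this term with an explicit corrector. When $\gamma=0$, we control it by the viscosity itself.

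Section \ref{sec:general} contains the inequalities on operators. In Section \ref{sec:chain}, we apply them to the chain, first with noise and then without. Section \ref{sec:ext} gives two extensions in the deterministic case, namely a rate of divergence and the result for the inverse square potential. Section \ref{sec:concl} lists what remains open.

\section{General results} \label{sec:general}

\subsection{Spectral representation}

Let $\cH$ be a real Hilbert space, which we complexify when using the spectral theorem. We consider two operators such that
\begin{itemize}
\item[\textbf{(G1)}] $A$ is skew-adjoint, with domain $\cD$;
\item[\textbf{(G2)}] $S$ is bounded and symmetric, and $S\ge\lambda$ for some $\lambda>0$.
\end{itemize}
The norms $\|f\|_+=\|S^{1/2}f\|$ and $\|f\|_-=\|S^{-1/2}f\|$ are dual to each other, and $\|f\|_-\le\lambda^{-1/2}\|f\|$. Since $S^{1/2}$ is bounded with a bounded inverse, $B=iS^{-1/2}AS^{-1/2}$ is self-adjoint on $S^{1/2}\cD$, and $S-A=S^{1/2}(1+iB)S^{1/2}$. Inverting and taking real parts gives the formula of \cite{HNW}:
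\begin{equation} \label{eq:HNW}
K(f):=\la f,(S-A)^{-1}f\ra=\int\frac{\mu(\dd y)}{1+y^2}, \qquad f\in\cH,
\end{equation}
where $\mu$ is the spectral measure of $B$ for the vector $S^{-1/2}f$.

In the absence of noise we will have $S=\lambda$. Let $\mu_f$ be the spectral measure of $iA$ for $f$. Then \eqref{eq:HNW} reads
\begin{equation} \label{eq:Klambda}
K(f)=K_\lambda(f):=\int\frac{\lambda}{\lambda^2+y^2}\,\mu_f(\dd y).
\end{equation}
Let $U_t=e^{tA}$ and $M_t=t^{-1}\int_{-t}^0U_{t'}\,\dd t'$. We have
\begin{equation} \label{eq:sinc}
\|M_tf\|^2=\int\frac{\sin^2(ty/2)}{(ty/2)^2}\,\mu_f(\dd y).
\end{equation}
The integrand is at least $1/2$ for $|y|\le1/t$, and is always at most $5/(1+t^2y^2)$. Hence
\begin{equation} \label{eq:compare}
\frac12\,\mu_f([-1/t,1/t])\le\|M_tf\|^2\le\frac5t\,K_{1/t}(f).
\end{equation}

\subsection{Statement of the inequalities}

The first part of the next result is a form of the variational bounds used for exclusion processes in \cite{LQSY}, and also in \cite{BG}. The second part replaces $Ag$ by its time averages, which is what makes it useful without noise.

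\begin{theorem} \label{th:ineq}
Assume \textbf{(G1)} and \textbf{(G2)}, and let $f\in\cH$ and $g\in\cD$. Then
\begin{equation} \label{eq:var}
K(f)\le\|f\|_-^2, \qquad \la f,g\ra^2\le K(f)\left(\|g\|_+^2+\|Ag\|_-^2\right).
\end{equation}
Moreover, for all $\lambda,t>0$ and all integers $L\ge0$,
\begin{align}
|\la f,g\ra|&\le K_\lambda(f)^{1/2}\left(\lambda\|g\|^2+\frac2\lambda\|M_tAg\|^2\right)^{1/2}+t\,\|f\|\,\|Ag\|, \label{eq:two}\\
|\la f,g\ra|&\le 2\|M_{2^L}f\|\,\|g\|+4\sum_{i=0}^{L-1}2^i\,\|M_{2^i}f\|\,\|M_{2^i}Ag\|+\|f\|\,\|Ag\|. \label{eq:dyadic}
\end{align}
\end{theorem}

\subsection{Proof of Theorem \ref{th:ineq}}

The measure $\mu$ in \eqref{eq:HNW} has mass $\|f\|_-^2$, which gives the first inequality. For the second one, write $\la f,g\ra=\la S^{-1/2}f,S^{1/2}g\ra$. By the Cauchy--Schwarz inequality,
\[
\la f,g\ra^2\le\|(1+B^2)^{-1/2}S^{-1/2}f\|^2\,\|(1+B^2)^{1/2}S^{1/2}g\|^2=K(f)\left(\|g\|_+^2+\|Ag\|_-^2\right).
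\]

Next, split $\la f,g\ra$ with the spectral projections of $iA$, and note that $\mu_{Ag}(\dd y)=y^2\mu_g(\dd y)$. The set $\{|y|>1/t\}$ contributes at most $t\|f\|\|Ag\|$. Its complement contributes at most
\[
K_\lambda(f)^{1/2}\left(\int_{|y|\le1/t}\frac{\lambda^2+y^2}{\lambda}\,\mu_g(\dd y)\right)^{1/2},
\]
and \eqref{eq:two} follows from \eqref{eq:compare}. For \eqref{eq:dyadic}, use instead the sets $\{|y|\le2^{-L}\}$, $\{2^{-i-1}<|y|\le2^{-i}\}$ for $0\le i<L$, and $\{|y|>1\}$. A set $E$ contributes at most $\mu_f(E)^{1/2}\mu_g(E)^{1/2}$. On the $i$-th shell we have $\mu_g(E)\le4^{i+1}\mu_{Ag}(E)$, and we apply \eqref{eq:compare} again. \qed

\section{Two dynamics for the chain} \label{sec:chain}

\subsection{Assumptions}

Adding an affine function to $V$ does not change \eqref{eq:chain}. After rescaling momenta and time, we may therefore take $T=1$ and $P=0$, and replace $V$ by $W=(V+Pr)/T+\mathrm{const}$. The stretches take values in $I=\R$ or $I=(0,\infty)$, and we assume from now on that
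\begin{itemize}
\item[\textbf{(A1)}] $W:I\to[1,\infty)$ is $C^2$ and tends to infinity at both ends of $I$;
\item[\textbf{(A2)}] $|W'|$ is bounded away from $0$ outside a compact subset of $I$;
\item[\textbf{(A3)}] $|W'|+|W''|\le CW^m$ for some $C,m\ge1$.
\end{itemize}
This holds at every temperature and pressure if $V$ is a nonconstant polynomial of even degree with positive leading coefficient, convex or not. It also holds for the Toda and Lennard-Jones potentials when $P>0$. Below, $C$ denotes constants which may depend on $W$, $\gamma$ and fixed exponents, but never on $N$, $\lambda$ or the scales that we introduce.

Let $\nu$ be the product measure with one-site density proportional to $e^{-p^2/2-W(r)}$, and let $\cH=L^2(\nu)$. Call a function \emph{tame} if it is bounded by a polynomial in the variables $W(r_x)$ and $|p_x|$. By \textbf{(A1)} and \textbf{(A2)}, $W$ is monotone near each end of $I$ and $|r|\le CW(r)$. So tame functions have moments of all orders, and
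\begin{equation} \label{eq:ibp}
\E[W'(r_0)F(r_0)]=\E[F'(r_0)]
\end{equation}
whenever $F$ is $C^1$ and $F,F'$ are tame.

The vector field \eqref{eq:chain} is divergence-free and preserves the total energy, whose level sets are compact. Its flow is thus global and preserves $\nu$. It induces a unitary group $U_t$ on $\cH$, whose generator $A$ satisfies \textbf{(G1)}. The domain of $A$ contains the tame $C^1$ functions with tame derivatives. Let $\nabla_xF$ be the increment of $F$ when $p_x$ and $p_{x+1}$ are exchanged. The operator $\nabla_x$ is bounded and symmetric, and the process has generator $A+\gamma\sum_x\nabla_x$. We take $S=\lambda-\gamma\sum_x\nabla_x$, so that \textbf{(G2)} holds and
\[
\|F\|_+^2=\lambda\|F\|^2+\frac\gamma2\sum_x\|\nabla_xF\|^2 .
\]

Set $w_x=W'(r_x)$, $e_x=p_x^2/2+W(r_x)$, $j_x=-w_xp_{x+1}$ and $\bar r=\E r_0$. Then $Ae_x=j_{x-1}-j_x$. We decompose $w_x=s_x+\sigma_x$, where $s_x$ is the orthogonal projection of $w_x$ on the span of $1$, $r_x$ and $e_x$. By \eqref{eq:ibp}, $\E w_0=\E[w_0e_0]=0$ and $\E[w_0r_0]=1$. It follows that $s_0\ne0$, and that
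\[
s_x=c^2(r_x-\bar r)+b\,(e_x-\E e_0), \qquad c^2=\E[w_0s_0]=\E[s_0^2]>0,
\]
for some $b\in\R$. The constant $c$ is the speed of sound, as is seen from
\begin{equation} \label{eq:sound}
As_x=c^2(p_{x+1}-p_x)+b\,(j_{x-1}-j_x), \qquad Ap_x=s_x-s_{x-1}+\sigma_x-\sigma_{x-1}.
\end{equation}
Let $\tau_x$ be the shift by $x$, and write $[F]=N^{-1/2}\sum_x\tau_xF$. The conductivity \eqref{eq:GK} and the viscosity are
\[
\kappa_N(\lambda)=K([j_0]), \qquad \zeta_N(\lambda)=K([\sigma_0]).
\]

We will use the orthogonal decomposition $F=\sum_\Lambda F_\Lambda$ of \cite{ES}, in which $F_\Lambda$ depends only on the sites of $\Lambda$ and has mean zero with respect to each of them. Say that $F$ is \emph{anchored} if it is a sum of functions of at most four sites, and has mean zero with respect to site $0$. Then $(\tau_xF)_\Lambda$ vanishes unless $x\in\Lambda$ and $|\Lambda|\le4$. The Cauchy--Schwarz inequality, applied for each $\Lambda$, gives
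\begin{equation} \label{eq:anchored}
\|[F]\|\le2\|F\| \qquad\text{if $F$ is anchored.}
\end{equation}
In particular, $\|[j_0]\|$ and $\|[\sigma_0]\|$ are bounded in $N$.

\subsection{An almost conserved quantity} \label{sec:g}

Fix a smooth even function $\Omega$, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. For integers $\ell\ge2$ and $N\ge10\ell$, let
\[
\omega(z)=\Omega\left(\frac{z-1/2}{\ell}\right), \qquad d(z)=\omega(z+1)-\omega(z).
\]
The function $d$ is odd and supported in $2\ell\le|z|\le3\ell$, and its differences of order $i\ge0$ are $O(\ell^{-1-i})$. Define
\[
g=\Big[s_0\sum_z\omega(z)p_z\Big], \qquad \Sigma=\sum_zd(z)s_z, \qquad \Pi=\sum_zd(z)p_{z+1}.
\]
The function $g$ is a quadratic charge, in the spirit of \cite{Prosen,Doyon}. Summing by parts, we find
\begin{equation} \label{eq:ASigma}
A\Sigma=\sum_z(d(z)-d(z+1))(c^2p_{z+1}-bj_z), \qquad A\Pi=\sum_z(d(z-1)-d(z))\,w_z .
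\end{equation}
Thus $\Sigma$, $\Pi$, $A\Sigma$ and $A\Pi$ depend only on the sites with $2\ell-1\le|x|\le3\ell+1$, and
\begin{equation} \label{eq:sizes}
\|\Sigma\|^2+\|\Pi\|^2\le C\ell^{-1}, \qquad \|A\Sigma\|^2\le C\ell^{-3}.
\end{equation}

\begin{lemma} \label{lem:g}
We have $\la[j_0],g\ra=-c^2$ and
\begin{equation} \label{eq:Ag}
Ag=[\sigma_0\Sigma]-b\,[j_0\Pi].
\end{equation}
Moreover, $\|g\|^2\le C\ell$ and $\|Ag\|^2+\sum_x\|\nabla_xg\|^2\le C/\ell$.
\end{lemma}

\begin{proof}
We have $\la[j_0],g\ra=-\sum_{x,y}\omega(y-x)\E[w_0p_1s_xp_y]$. Since $s_x$ is even in each momentum, only $y=1$ contributes. Since $w_0$ is centered, only $x=0$ contributes. This leaves $-\omega(1)\E[w_0s_0]=-c^2$.

By \eqref{eq:sound} and summation by parts,
\[
\sqrt N\,Ag=\sum_{x,y}d(y-x)\left(c^2p_xp_y-s_xs_y-s_x\sigma_y\right)-b\sum_{x,y}d(y-x-1)\,j_xp_y .
\]
As $d$ is odd, the sums involving $p_xp_y$ and $s_xs_y$ vanish, and the rest is \eqref{eq:Ag}. The bounds on $\|g\|$ and $\|Ag\|$ follow from \eqref{eq:anchored} and \eqref{eq:sizes}.

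Finally, the terms of $\sqrt N g$ that involve only sites $0$ and $1$ add up to $(s_0+s_1)(p_0+p_1)$, which is invariant under the exchange of $p_0$ and $p_1$. The other terms give
\[
\sqrt N\,\nabla_0g=(p_1-p_0)\Sigma+\frac b2(p_1^2-p_0^2)\Pi ,
\]
and we conclude by \eqref{eq:sizes} and translation invariance.
\end{proof}

\subsection{With exchange noise}

\subsubsection{Result}

\begin{theorem} \label{th:noise}
Assume \textbf{(A1)}, \textbf{(A2)}, \textbf{(A3)}, and let $\gamma>0$. There is a constant $C$ such that, for all $0<\lambda<1$ and all $N\ge20\lambda^{-3/4}$,
\[
C^{-1}\lambda^{-1/4}\le\kappa_N(\lambda)\le C\lambda^{-1/2}.
\]
In particular, the Green--Kubo conductivity is infinite.
\end{theorem}

The upper bound is the analogue of the one in \cite{BBO2}, and the lower bound is the new statement. The proof uses a second integer scale $n$, with $2\le n\le\ell$.

\subsubsection{Preparation}

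We first record which functions the noise controls.

\begin{lemma} \label{lem:noise}
Let $\gamma>0$ and $0<\lambda<1$.
\begin{enumerate}
\item If $F$ is a sum of functions of at most four sites, then $\|F\|_+\le C\|F\|$.
\item For every $F\in\cH$, we have $\|[\nabla_0F]\|_-\le C\|F\|$.
\item Fix tame centered functions $\xi=\xi(r_0,p_0)$ and $\chi(p)$, and let $\Theta\in\{1,\Sigma,\Pi\}$. Then
\[
\|[\xi\,\chi(p_1)\Theta]\|_-^2\le C\left(n+\frac1{\lambda n}\right)\|\Theta\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\nabla_x$ has norm at most $2$, and kills $F_\Lambda$ unless $\Lambda$ meets $\{x,x+1\}$. When $|\Lambda|\le4$, this happens for at most eight values of $x$. So $\sum_x\|\nabla_xF\|^2\le32\|F\|^2$, which proves the first point. The second one follows by duality from
\[
\la[\nabla_0F],G\ra=N^{-1/2}\sum_x\la\tau_xF,\nabla_xG\ra\le\|F\|\Big(\sum_x\|\nabla_xG\|^2\Big)^{1/2}.
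\]

For the third point, $\xi$ and $\Theta$ do not depend on the sites $1,\dots,n$, so that
\[
\xi\,\chi(p_1)\Theta=\frac1n\sum_{y=1}^n\xi\,\chi(p_y)\Theta-\sum_{i=1}^{n-1}\Big(1-\frac in\Big)\nabla_i\big(\xi\,\chi(p_i)\Theta\big).
\]
The first sum is anchored and has squared norm at most $C\|\Theta\|^2/n$. It accounts for the term $1/(\lambda n)$. The bracket of the second sum equals $[\nabla_0F]$, where
\[
F=\sum_{i=1}^{n-1}\Big(1-\frac in\Big)\tau_{-i}\big(\xi\,\chi(p_i)\Theta\big).
\]
The $i$-th term has mean zero with respect to site $-i$, on which no other term depends. The terms are thus orthogonal, and $\|F\|^2\le Cn\|\Theta\|^2$. It remains to use the second point.
\end{proof}

This handles $j_0=-w_0p_1$, but not $\sigma_0$. We now show that $\sigma_0$ is a time derivative, up to a small error and to terms covered by Lemma \ref{lem:noise}. That the Hamiltonian flow transfers mixing from the momenta to the stretches is the idea behind the ergodic theorems of \cite{FFL,OX}. Here we need an explicit version of it. Let
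\[
\Psi=\sum_{y=1}^n\Big(1-\frac{y-1}n\Big)p_y, \qquad \bar w=\frac1n\sum_{y=1}^nw_y, \qquad\text{so that}\quad A\Psi=\bar w-w_0 .
\]

\begin{lemma} \label{lem:corrector}
There is a $C^1$ function $h=h(r_0)$, depending only on $W$, such that $h$ and $h'$ are tame, $\E h=0$, $\E h'=-b/2$, and $u=h\Psi$ satisfies
\begin{equation} \label{eq:corrector}
Au-\sigma_0=h\bar w+\Big(h'+\frac b2\Big)(p_1^2-1)-h'p_0p_1+\nabla_0\Big(h'p_0(\Psi-p_1)-\frac b2p_0^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma_0=v(r_0)-\frac b2(p_0^2-1)$, where $v=W'-c^2(r-\bar r)-b(W-\E W)$. Since $\sigma_0$ is orthogonal to $1$, $r_0$ and $e_0$,
\[
\E v=0, \qquad \E[v\,r_0]=0, \qquad \E[v\,W]=b/2 .
\]
Define
\[
h(r)=e^{W(r)}\int_{\inf I}^rv\,e^{-W}=-e^{W(r)}\int_r^{\infty}v\,e^{-W},
\]
which solves $h'-W'h=v$. Near either end of $I$, we have $|v|\le CW^m|W'|$ by \textbf{(A2)} and \textbf{(A3)}. Taking $W$ as the variable in the corresponding integral gives $|h|\le CW^m$. So $h$ and $h'$ are tame. By \eqref{eq:ibp}, $\E[vF]=-\E[hF']$ for $F=r$ and $F=W$. This yields $\E h=0$ and $\E h'=\E[hW']=-b/2$.

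We now compute
\begin{align*}
Au&=h(\bar w-w_0)+h'(p_1-p_0)\Psi\\
&=h\bar w+v+h'(p_1^2-1)-h'p_0p_1+h'(p_1-p_0)(\Psi-p_1).
\end{align*}
Substitute $v=\sigma_0+\frac b2(p_1^2-1)-\frac b2(p_1^2-p_0^2)$. Since $\Psi-p_1$ depends on neither $p_0$ nor $p_1$, the result is \eqref{eq:corrector}.
\end{proof}

\subsubsection{Proof of Theorem \ref{th:noise}}

Take $n=\lceil\lambda^{-1/2}\rceil$ and $\ell=\lceil\lambda^{-3/4}\rceil$, so that $2\le n\le\ell\le N/10$. The upper bound follows from the first inequality in \eqref{eq:var} and the third point of Lemma \ref{lem:noise}, with $\Theta=1$.

For the lower bound, we use the test function
\[
\tilde g=g-[u\Sigma].
\]
Each term of $u\Sigma$ is a product of centered functions of three distinct sites, and is thus orthogonal to every $j_x$. By Lemma \ref{lem:g}, $\la[j_0],\tilde g\ra=-c^2$. Moreover, $u\Sigma$ is anchored, and $\|u\Sigma\|^2=\|u\|^2\|\Sigma\|^2\le Cn/\ell$. Lemma \ref{lem:g} and the first point of Lemma \ref{lem:noise} then give
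\[
\|\tilde g\|_+^2\le C\left(\lambda\ell+\frac n\ell\right).
\]

By \eqref{eq:Ag},
\[
A\tilde g=-[(Au-\sigma_0)\Sigma]-b\,[j_0\Pi]-[u\,A\Sigma].
\]
We insert \eqref{eq:corrector}, and bound each of the resulting terms in $\|\cdot\|_-^2$.
\begin{itemize}
\item The function $h\bar w\Sigma$ is anchored, so it contributes at most $C/(\lambda n\ell)$.
\item The functions $(h'+b/2)(p_1^2-1)\Sigma$, $h'p_0p_1\Sigma$ and $j_0\Pi$ fall under the third point of Lemma \ref{lem:noise}, with $\xi=h'+b/2$, $\xi=h'p_0$ and $\xi=-w_0$. They contribute at most $Cn/\ell+C/(\lambda n\ell)$.
\item Multiplication by $\Sigma$ commutes with $\nabla_0$. By the second point of Lemma \ref{lem:noise}, the last term of \eqref{eq:corrector} contributes at most $Cn/\ell$.
\item The function $u\,A\Sigma$ is anchored. By \eqref{eq:sizes}, it contributes at most $Cn/(\lambda\ell^3)$, which is at most $C/(\lambda n\ell)$.
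\end{itemize}
The second inequality in \eqref{eq:var} now gives
\[
c^4\le C\kappa_N(\lambda)\left(\lambda\ell+\frac n\ell+\frac1{\lambda n\ell}\right)\le C\lambda^{1/4}\kappa_N(\lambda),
\]
as required. \qed

\subsection{Without noise}

\subsubsection{Result}

In the rest of the paper, $\gamma=0$, so that only the initial condition is random.

\begin{theorem} \label{th:det}
Assume \textbf{(A1)}, \textbf{(A2)}, \textbf{(A3)}, and let $\gamma=0$. The limits
\[
\kappa(\lambda)=\lim_{N\to\infty}\kappa_N(\lambda), \qquad \zeta(\lambda)=\lim_{N\to\infty}\zeta_N(\lambda), \qquad D=\lim_{\lambda\to0}\lambda\,\zeta(\lambda)
\]
exist, and
\[
\liminf_{\lambda\to0}\kappa(\lambda)\ge C^{-1}D^{-1/2},
\]
where the right-hand side is infinite if $D=0$. In all cases, $\kappa(\lambda)+\zeta(\lambda)\to\infty$ as $\lambda\to0$.
\end{theorem}

The number $D$ is the Drude weight of the stress. It vanishes exactly when the infinite-volume time correlation of $[\sigma_0]$ tends to $0$ in Ces\`aro mean, however slowly.

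\subsubsection{Preparation}

We need to know that information travels at an almost finite speed. The argument is classical, see \cite{LLL,MPPT}, and we include the version that we use. Let $\varphi$ stand for $j_0$ or $\sigma_0$. For an integer $R\ge1$, close the sites $-R,\dots,R$ into a ring, and let $\varphi^R_t$ be the value of $\varphi$ at time $t$ for the dynamics on this smaller ring. It is a function of the initial data in $[-R,R]$, and has the same law as $\varphi$. For $k\in(2\pi/N)\Z$, write $[F]_k=N^{-1/2}\sum_xe^{ikx}\tau_xF$.

\begin{lemma} \label{lem:local}
Fix $0<\delta<1$ and $q\ge1$. If $N\ge2R+1$ and $|t|\le R^{1-\delta}$, then
\begin{equation} \label{eq:local}
\|U_t\varphi-\varphi_t^R\|_{L^4}\le CR^{-q}.
\end{equation}
If, in addition, $\Theta$ depends only on the sites in $[-30R,30R]$, then
\begin{equation} \label{eq:local2}
\Var\big([(U_t\varphi-\varphi^R_t)\Theta]_k\big)^{1/2}\le CR^{-q}\|\Theta\|_{L^4}.
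\end{equation}
\end{lemma}

\begin{proof}
On either ring, the supremum of $e_x$ over a time interval of length one is at most its initial value plus the integral of $|j_{x-1}|+|j_x|$. By stationarity, each moment of this supremum is bounded by a constant. Set $H=R^{\delta/2m}$. By a union bound, outside an event whose probability decays faster than any power of $R$, both solutions satisfy $e_x(t)\le H$ for all $|x|\le R$ and $|t|\le R$. By H\"older's inequality, the exceptional event contributes at most $CR^{-q}$ to \eqref{eq:local}.

On its complement, $W\le H+C$ on the segment joining the two values of $r_x(t)$, because $W$ is monotone near the ends of $I$. So $|W''|\le CR^{\delta/2}$ on this segment. Let $\Delta_i(t)$ be the largest difference between the coordinates of the two solutions at the sites $|x|\le i$. For $t\ge0$ and $i<R$, the equations give
\[
\Delta_i(t)\le CR^{\delta/2}\int_0^t\Delta_{i+1}(t')\,\dd t', \qquad \Delta_R(t)\le CH .
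\]
Iterating, $\Delta_1(t)\le CH(CR^{1-\delta/2})^{R-1}/(R-1)!\le Ce^{-R}$. Negative times are treated in the same way. Between the two solutions, the gradient of $\varphi$ is at most a constant times a power of $R$. This proves \eqref{eq:local}, for every $q$.

For \eqref{eq:local2}, note that $\Var([F]_k)\le2a\|F\|^2$ if $F$ depends on $a$ consecutive sites. Write $U_t\varphi-\varphi^R_t$ as a telescoping sum along the rings of radii $R,2R,4R,\dots$, ending with the ring of size $N$. After multiplication by $\Theta$, the $i$-th difference depends on at most $C2^iR$ consecutive sites. By \eqref{eq:local}, its $L^2$ norm is at most $C(2^iR)^{-q-1}\|\Theta\|_{L^4}$. Summing over $i$ gives the result.
\end{proof}

By \eqref{eq:local2} with $\Theta=1$, the correlation $\la[\varphi],U_t[\varphi]\ra$ is within $CR^{-q}$ of $\la[\varphi],[\varphi_t^R]\ra$, which does not depend on $N$ once $N$ is large. So it converges as $N\to\infty$, locally uniformly in $t$. By L\'evy's continuity theorem, $\mu_{[\varphi]}$ converges weakly to a finite measure, which we denote by $\mu^j$ or $\mu^\sigma$. In view of \eqref{eq:Klambda}, the limits in Theorem \ref{th:det} exist, and
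\begin{equation} \label{eq:atoms}
D=\mu^\sigma(\{0\}), \qquad \zeta(\lambda)\ge D/\lambda, \qquad \kappa(\lambda)\ge\mu^j(\{0\})/\lambda .
\end{equation}

For a centered function $X$ of finitely many sites of $\Z$, and $k\in\R$, define $|X|_k\ge0$ by
\[
|X|_k^2=\sum_{x\in\Z}e^{ikx}\,\E[X\,\tau_xX].
\]
This is an even trigonometric polynomial in $k$. It equals $\|[X]_k\|^2$ when $N$ is large and $k\in(2\pi/N)\Z$. Let $X^R_t=t^{-1}\int_{-t}^0\varphi^R_{t'}\,\dd t'$, and choose $k_N\in(2\pi/N)\Z$ tending to $k$. By \eqref{eq:local2} again, the limit
\[
\eps_\varphi(t,k)=\lim_{N\to\infty}\|M_t[\varphi]_{k_N}\|
\]
exists, and
\begin{equation} \label{eq:eps}
\big|\,\eps_\varphi(t,k)-|X^R_t|_k\,\big|\le CR^{-q}, \qquad 0<t\le R^{1-\delta}.
\end{equation}
In particular, $\eps_\varphi$ is continuous in $k$. Since $U_t$ is unitary, $\eps_\varphi$ is bounded, and
\begin{equation} \label{eq:subadd}
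\eps_\varphi(it,k)\le\eps_\varphi(t,k), \qquad i=1,2,\dots
\end{equation}
The time averages of $Ag$ are controlled by the values of $\eps_\varphi$ at wave numbers of order $1/\ell$. To state this, set
\[
\eta_\ell(t)^2=\int_{-\pi}^{\pi}\left(\eps_j(t,k)^2+\eps_\sigma(t,k)^2\right)\frac{\ell\,\dd k}{(1+\ell|k|)^4}.
\]

\begin{lemma} \label{lem:average}
Fix $0<\delta<1$. Let $\ell\ge4$, $R=\lfloor\ell/4\rfloor$ and $0<t\le R^{1-\delta}$. Then
\[
\limsup_{N\to\infty}\|M_tAg\|\le C\ell^{-1/2}\left(\eta_\ell(t)+\frac1\ell\int_0^t\eta_\ell(t')\,\dd t'\right)+C\ell^{-2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Ag}, we must bound the standard deviation of the centered variable $M_t[\varphi\Theta]$, for $(\varphi,\Theta)=(\sigma_0,\Sigma)$ and $(j_0,\Pi)$. An integration by parts in time gives
\[
M_t(\varphi\Theta)=(M_t\varphi)\,\Theta-\int_0^t\frac{t'}{t}\,U_{t'-t}\big((M_{t'}\varphi)\,A\Theta\big)\,\dd t' .
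\]
It is thus enough to prove that, for $\Theta\in\{\Sigma,\Pi,\ell A\Sigma,\ell A\Pi\}$ and all $0<t\le R^{1-\delta}$,
\begin{equation} \label{eq:goal}
\limsup_{N\to\infty}\Var\big([(M_t\varphi)\Theta]\big)^{1/2}\le C\ell^{-1/2}\eta_\ell(t)+C\ell^{-2}.
\end{equation}
By \eqref{eq:ASigma}, each such $\Theta$ has the form $\sum_z\vartheta(z)\tau_z\chi$, where $\chi$ is a fixed centered function of the sites $0$ and $1$. Here $\sum|\vartheta|\le C$, and the absolute values of the second differences of $\vartheta$ add up to at most $C\ell^{-2}$. Consequently
\begin{equation} \label{eq:Theta}
\|\Theta\|_{L^4}\le C, \qquad |\Theta|_k\le C(1+\ell|k|)^{-2}\quad\text{for }|k|\le\pi .
\end{equation}
By \eqref{eq:local2}, replacing $M_t\varphi$ with $X=X_t^R$ in \eqref{eq:goal} costs at most $C\ell^{-2}$.

We claim that, for every $x\in\Z$,
\begin{equation} \label{eq:wick}
\E[X\Theta\,\tau_x(X\Theta)]=\E[X\,\tau_xX]\,\E[\Theta\,\tau_x\Theta]+\E[X\,\tau_x\Theta]\,\E[\Theta\,\tau_xX].
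\end{equation}
Recall that $\Theta$ does not depend on the sites with $|y|<2\ell-1$. If $|x|\le2R$, the pair $(X,\tau_xX)$ is therefore independent of the pair $(\Theta,\tau_x\Theta)$, and \eqref{eq:wick} holds. If $|x|>2R$, then $X$ and $\tau_xX$ have no site in common, and the first product vanishes. Expand both sides, and consider one summand $\chi'$ of $\Theta$ and one summand $\chi''$ of $\tau_x\Theta$. Their contributions to both sides vanish unless $\chi''$ shares a site with $X$ and $\chi'$ shares a site with $\tau_xX$. In that case $|x|\ge2\ell-1-R>2R+2$, so $X\chi''$ and $\chi'\tau_xX$ are independent. This proves the claim.

We sum \eqref{eq:wick} over $x$ and use Parseval's identity. By the Cauchy--Schwarz inequality, the Fourier transform of $x\mapsto\E[X\tau_x\Theta]$ has modulus at most $|X|_k|\Theta|_k$. For large $N$, we obtain
\[
\|[X\Theta]\|^2\le\frac1\pi\int_{-\pi}^\pi|X|_k^2\,|\Theta|_k^2\,\dd k .
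\]
Together with \eqref{eq:eps} and \eqref{eq:Theta}, this gives \eqref{eq:goal}.
\end{proof}

\subsubsection{Proof of Theorem \ref{th:det}}

Fix $t>0$, and then $\rho>0$ such that $\rho^2>\eps_j(t,0)^2+\eps_\sigma(t,0)^2$. The functions $\eps_\varphi$ are bounded, and continuous in $k$. So Lemma \ref{lem:average}, with $\delta=1/2$, gives
\[
\limsup_{N\to\infty}\|M_tAg\|\le C\rho\,\ell^{-1/2}
\]
for all large $\ell$, where $C$ does not depend on $t$ or $\rho$. Apply \eqref{eq:two} with $f=[j_0]$, use Lemma \ref{lem:g}, and let $N\to\infty$. We get
\[
c^2\le C\kappa(\lambda)^{1/2}\left(\lambda\ell+\frac{\rho^2}{\lambda\ell}\right)^{1/2}+Ct\,\ell^{-1/2}.
\]
The choice $\ell=\lceil\rho/\lambda\rceil$ shows that $\liminf_{\lambda\to0}\kappa(\lambda)\ge1/(C\rho)$.

By \eqref{eq:sinc} and dominated convergence, $\eps_j(t,0)^2+\eps_\sigma(t,0)^2$ tends to $\mu^j(\{0\})+D$ as $t\to\infty$. If $\mu^j(\{0\})=0$, we may thus take any $\rho>\sqrt D$. If $\mu^j(\{0\})>0$, then $\kappa(\lambda)\to\infty$ by \eqref{eq:atoms}. This proves the lower bound. The last statement follows, since $\zeta(\lambda)\ge D/\lambda$. \qed

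\section{Extensions} \label{sec:ext}

We keep the assumptions and the notation of Theorem \ref{th:det}.

\subsection{Rate of divergence}

In the previous proof, the averaging time $t$ was fixed. Letting it grow almost as fast as $\ell$ gives a power law.

\begin{theorem} \label{th:rate}
Let $\gamma=0$ and $\alpha,\beta\in[0,1)$. If $\kappa(\lambda)=O(\lambda^{-\alpha})$ and $\zeta(\lambda)=O(\lambda^{-\beta})$ as $\lambda\to0$, then
\begin{equation} \label{eq:rate}
(1-\alpha)\big(3-\max(\alpha,\beta)\big)\le2 .
\end{equation}
Consequently, for every $\alpha<2-\sqrt3$,
\[
\limsup_{\lambda\to0}\lambda^\alpha\big(\kappa(\lambda)+\zeta(\lambda)\big)=\infty .
\]
\end{theorem}

The hypotheses concern only the wave number $0$, whereas Lemma \ref{lem:average} involves small nonzero wave numbers. The next lemma passes from one to the other.

\begin{lemma} \label{lem:wave}
Suppose that $\eps_\varphi(t,0)\le Ct^{-a}$ for all $t>0$, where $0<a\le1/2$. Then, for every $0\le\theta<a$,
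\begin{equation} \label{eq:wave}
\eps_\varphi(t,k)\le C\big(t^{-\theta}+|k|^\theta\big), \qquad t>0,\ k\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Since $\eps_\varphi$ is bounded, the exponents $\theta\in[0,a)$ for which \eqref{eq:wave} holds form an interval containing $0$. Let $\theta$ be one of them. Take $\delta>0$, $t\ge1$ and $R=\lceil t^{1+\delta}\rceil$. The function $Q(k)=|X_t^R|_k^2$ is an even trigonometric polynomial of degree at most $2R$. By \eqref{eq:eps}, it differs from $\eps_\varphi(t,k)^2$ by at most $C/t$.

Let $\psi$ be a Schwartz function whose Fourier transform equals $1$ on $[-2,2]$. Then
\[
Q(k)=\int Q(k-y/R)\,\psi(y)\,\dd y, \qquad Q''(k)=R^2\int Q(k-y/R)\,\psi''(y)\,\dd y .
\]
For $|k|\le1/t$, \eqref{eq:wave} gives $Q(k-y/R)\le Ct^{-2\theta}(1+|y|)$, and so $|Q''(k)|\le CR^2t^{-2\theta}$. As $Q'(0)=0$, Taylor's formula yields
\[
\eps_\varphi(t,k)\le C\big(t^{-a}+|k|\,t^{1+\delta-\theta}\big), \qquad |k|\le1/t .
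\]
For $0<|k|\le1$, set $t_k=|k|^{-1/(1+\delta+a-\theta)}$, which lies in $[1,1/|k|]$. We have just shown that $\eps_\varphi(t,k)\le Ct^{-a}$ for $1\le t\le t_k$, and this is trivial for $t\le1$. Any $t>t_k$ is an integer multiple of a number in $[t_k/2,t_k]$, so that $\eps_\varphi(t,k)\le Ct_k^{-a}$ by \eqref{eq:subadd}. Hence \eqref{eq:wave} holds with the exponent $a/(1+\delta+a-\theta)$.

The supremum $\theta^*\le a$ of the interval therefore satisfies $\theta^*(1+a-\theta^*)\ge a$. This means that $(a-\theta^*)(1-\theta^*)\le0$, whence $\theta^*=a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rate}]
Set $a_0=(1-\alpha)/2$ and $a=(1-\max(\alpha,\beta))/2$. By \eqref{eq:compare}, $\eps_j(t,0)\le Ct^{-a_0}$, and the hypothesis of Lemma \ref{lem:wave} holds for both $j_0$ and $\sigma_0$. Fix $0<\theta<a$ and $0<\delta<1$, and let $\theta'=(1-\delta)\theta$. The lemma gives $\eta_\ell(t)\le Ct^{-\theta}$ for $0<t\le\ell$. We insert this in Lemma \ref{lem:average}. Since $\|M_{2^i}Ag\|$ is nonincreasing in $i$, we obtain
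\[
\limsup_{N\to\infty}\|M_{2^i}Ag\|\le C\ell^{-1/2}\big(2^{-i\theta}+\ell^{-\theta'}\big) \qquad\text{for all } i\ge0 .
\]
Choose $L$ such that $\ell^{1+\theta'}\le2^L<2\ell^{1+\theta'}$, and apply \eqref{eq:dyadic} with $f=[j_0]$. As $a_0+\theta<1$,
\begin{align*}
c^2&\le C2^{-La_0}\ell^{1/2}+C\ell^{-1/2}\sum_{i<L}2^{i(1-a_0)}\big(2^{-i\theta}+\ell^{-\theta'}\big)+C\ell^{-1/2}\\
&\le C\ell^{1/2-a_0(1+\theta')}+C\ell^{-1/2}.
\end{align*}
This holds for all large $\ell$, so $a_0(1+\theta')\le1/2$. Letting $\theta'\to a$ gives \eqref{eq:rate}. For $\beta=\alpha$, it reads $\alpha^2-4\alpha+1\le0$, which forces $\alpha\ge2-\sqrt3$.
\end{proof}

\subsection{The inverse square potential}

Scale invariance is known to suppress the bulk viscosity of a fluid, see e.g. \cite{Son}. In our setting, it gives a deterministic chain for which the conductivity itself can be shown to diverge.

\begin{cor} \label{cor:square}
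Let $\gamma=0$, $V(r)=r^{-2}$ on $(0,\infty)$, and $T,P>0$. Then $\zeta(\lambda)$ is bounded as $\lambda\to0$. Hence $\kappa(\lambda)\to\infty$, and $\limsup_{\lambda\to0}\lambda^\alpha\kappa(\lambda)=\infty$ for every $\alpha<2-\sqrt3$.
\end{cor}

\begin{proof}
Let $Y=p_0^2-(r_0-\bar r)w_0$. By \eqref{eq:ibp}, $Y$ is orthogonal to $1$, $r_0$ and $e_0$. For this potential, $rW'+2W$ is an affine function of $r$. So $Y-\bar rw_0=p_0^2-r_0w_0$ lies in the span of $1$, $r_0$ and $e_0$. It follows that $Y=\bar r\sigma_0$, where $\bar r>0$.

Take $u=(r_0-\bar r)\Psi$, with $\Psi$ as in Lemma \ref{lem:corrector} and $N$ large. Then $Au=(r_0-\bar r)(\bar w-w_0)+(p_1-p_0)\Psi$. Shifting the term $p_1\Psi$ by one site, we find
\[
\bar r\,[\sigma_0]=A[u]-[F], \qquad F=(r_0-\bar r)\bar w-\frac{p_0}n\sum_{y=1}^np_y .
\]
By \eqref{eq:anchored}, $\|[u]\|^2\le Cn$ and $\|[F]\|^2\le C/n$. By \eqref{eq:Klambda}, $K_\lambda$ is a nonnegative quadratic form, with $K_\lambda(A[u])\le\lambda\|[u]\|^2$ and $K_\lambda([F])\le\|[F]\|^2/\lambda$. Thus $\zeta(\lambda)\le C(\lambda n+1/(\lambda n))$, and we choose $n=\lceil1/\lambda\rceil$. The statements on $\kappa$ follow from Theorem \ref{th:det} with $D=0$, and from Theorem \ref{th:rate} with $\beta=0$.
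\end{proof}

\section{Conclusion} \label{sec:concl}

With exchange noise, the conductivity is infinite for every potential in our class. Our bounds leave its exponent between $1/4$ and $1/2$. The prediction of \cite{Spohn} is $1/3$ in the generic case, and $1/2$ for an even potential at zero pressure. Reaching these values by the present method would require a better corrector than that of Lemma \ref{lem:corrector}.

Without noise, the divergence of the conductivity alone is reduced to the equality $D=0$. This is expected for FPUT potentials, but we have not proved it. Finally, all our statements concern the Green--Kubo formula at equilibrium. It would be interesting to deduce from them a lower bound on the stationary current in a chain whose ends are held at different temperatures.

\end{document}
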